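\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\pa}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\rb}{\bar\rho}
\newcommand{\Gb}{\bar\Gamma}
\newcommand{\kb}{\underline{\kappa}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\allowdisplaybreaks[1]

\title{Instability of Minkowski space for self-gravitating\\
charged scalar fields with slowly decaying data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the threshold for the stability of Minkowski space as a spherically
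symmetric solution of the Einstein equations coupled to a massless charged scalar
field. If the incoming radiation and its derivatives are measured in $L^p$, then
small data have global solutions for $p\le2$, while for every $p>2$ there are
arbitrarily small, smooth, compactly supported data that form a black hole. For an
uncharged field stability is known for all $p<\infty$. We also show that in the
stable range the mass need not be radiated: there are small data, decaying almost
like $r^{-3/4}$, whose development has no black hole and keeps all but an
arbitrarily small fraction of its Bondi mass forever. The proofs use an asymptotic
system in which a long wave gives a mass to the waves that it crosses.
\end{abstract}

\section{Introduction}

This paper concerns small solutions of the Einstein equations coupled to a massless
charged scalar field, when the incoming radiation decays slowly. We determine the
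integrability at which Minkowski space ceases to be stable in spherical symmetry,
and we show that on the stable side of this threshold the mass can fail to reach
null infinity. The two effects have the same origin. A very long wave can have a
large amplitude $r\phi$ although its derivatives are tiny, and while it crosses a
second wave it makes that wave massive. We use this once in a linear regime, to
compress a wave, and once in a nonlinear regime, to delay a wave indefinitely.

The equations are
\begin{equation}\label{eq:EMKG}
\mathrm{Ric}_{\alpha\beta}-\tfrac12\mathrm{R}\,g_{\alpha\beta}=2k\,T_{\alpha\beta},\qquad
D^\alpha D_\alpha\phi=0,\qquad
\nabla^\beta F_{\alpha\beta}=\Im(\phi\overline{D_\alpha\phi}),
\end{equation}
where $k>0$ is $4\pi$ times Newton's constant, $D=\nabla+iA$, $F=dA$, and
\[
T_{\alpha\beta}=\Re(D_\alpha\phi\overline{D_\beta\phi})
+F_{\alpha\gamma}F_\beta{}^\gamma
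-g_{\alpha\beta}\big(\tfrac12D^\gamma\phi\overline{D_\gamma\phi}
+\tfrac14F^{\gamma\delta}F_{\gamma\delta}\big).
\]
In spherical symmetry we write
\[
g=-\Omega^2du\,dv+r^2d\omega^2,\qquad F=\frac{\Omega^2Q}{2r^2}\,du\wedge dv,\qquad
\mu=1-g(\nabla r,\nabla r)=\frac{2kM}{r},
\]
with the centre at $u=v$. Thus $Q$ is the charge, and $kM$ the Hawking mass, of a
sphere of symmetry. A sphere is trapped if $r_u<0$ and $r_v<0$. As in
\cite{C86,LOY18} the data are posed on the outgoing cone $u=0$, on which we take
$v=2r$ and $A_v=0$. They consist of one smooth complex function
\[
G(v)=(r\phi)(0,v),\qquad G(0)=0,
\]
which determines the initial charge $Q=-\int_0^v\Im(\overline GG')\,dv'$. We set
\[
\|G\|_{N,p}=\sum_{j=1}^N\|\pa_v^jG\|_{L^p(0,\infty)}+\|Q/r\|_{L^p(0,\infty)} .
\]

\begin{theorem}\label{thm:main}
Let $k>0$, $N\ge3$ and $1\le p\le\infty$.

\noindent(i) If $p\le2$, there is $\ve_0>0$ such that for $\|G\|_{N,p}\le\ve_0$ the
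solution of \eqref{eq:EMKG} exists for all $0\le u\le v<\infty$, and
\begin{equation}\label{eq:close}
|2r_v-1|+|2r_u+1|+|\Omega^2-1|+\mu\le1/10 .
\end{equation}

\noindent(ii) If $p>2$, then for every $\ve>0$ there is $G\in C_c^\infty(0,\infty)$,
with vanishing initial charge and $\|G\|_{N,p}<\ve$, whose development contains a
trapped sphere. In fact, given $0<\gamma<1/2$, one can arrange that for some $v_0$
\begin{equation}\label{eq:ptw}
|\pa_v^jG(v)|\le\ve\,\langle v-v_0\rangle^{-\gamma},\qquad 1\le j\le N .
\end{equation}
\end{theorem}

Here $\langle x\rangle=\sqrt{1+x^2}$. By \eqref{eq:close} every outgoing cone
reaches infinity, and the centre and null infinity have infinite length. A trapped
sphere, on the other hand, lies inside a black hole \cite{K13}.

The instability is caused by the charge, even though the data carry no electric
field. For real $\phi$, Luk, Oh and Yang \cite{LOY18} proved future causal geodesic
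completeness whenever $|G'|+|G''|\le\ve$ and
$\int_{v_1}^{v_2}|G'|\le\ve(v_2-v_1)^{1-\gamma}$ on all intervals, for any fixed
$\gamma>0$ and small $\ve$. This covers $\|G\|_{3,p}\ll1$ for every $p<\infty$.

For a solution satisfying \eqref{eq:close} the Bondi mass $M(u,\infty)$ is
nonincreasing. Let $M_i=M(0,\infty)$ and $M_f=\lim_{u\to\infty}M(u,\infty)$. For
real, rapidly decaying data Christodoulou \cite{C87} showed that $M_f>0$ forces a
black hole. For small real data $M_f=0$ as soon as the field decays faster than
$r^{-1/2}$, by Liu and Zhang \cite{LZ24}. This is false for a charged field.

\begin{theorem}\label{thm:bondi}
Let $k>0$, $N\ge3$ and $0<\ve<1/4$. There is a smooth $G$, vanishing for $v\le1$,
with vanishing initial charge and
\[
|\pa_v^jG(v)|\le\ve\,v^{1/4+\ve-j},\qquad 0\le j\le N,
\]
whose development is global, satisfies \eqref{eq:close}, and has
\[
M_f\ge(1-\ve)M_i>0 .
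\]
\end{theorem}

So the initial field is $O(\ve r^{-3/4+\ve})$, and each derivative gains a power of
$r$. The mass is not held by a soliton. The proof shows that it travels outwards
in a shell that lags behind the light cone, at $u=v^{1/2+o(1)}$.

\begin{remark}\upshape
In \eqref{eq:ptw} further derivatives do not gain decay. We do not know whether
black holes can form from data with $|\pa_v^jG|\le\ve\langle v\rangle^{1-\gamma-j}$
and $|Q|\le\ve\langle v\rangle^{1-\gamma}$ for some $\gamma>0$. We also do not
prove that the rate $r^{-3/4}$ in Theorem~\ref{thm:bondi} is optimal.
\end{remark}

\subsection{Relation to the scattering problem}

Lindblad and Schlue \cite{LS17} construct global solutions of semilinear systems
with the null or the weak null condition from a small radiation field that decays
at a polynomial rate. Their models are drawn from the Einstein and the
Maxwell--Klein--Gordon equations, and they leave asymptotic completeness aside. Two
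questions arise for the physical equations themselves. How little decay of the
radiation is enough for a global solution? And does the outgoing radiation then
account for the whole solution?

For the linear wave equation $r\phi=G(v)-G(u)$, so $G$ plays the part of the
incoming radiation field. The natural space is $G'\in L^2$, in which Friedlander's
map is an isometry \cite{F80}. Theorem~\ref{thm:main} says that for \eqref{eq:EMKG}
global existence holds up to this space and fails immediately beyond it.
Theorem~\ref{thm:bondi} says that in this space the radiated energy can be an
arbitrarily small part of the total.

\subsection{The asymptotic system}

Consider a thin spherical shell at a large radius. Let $U$ be a rescaled null
coordinate across the shell, and let $\sigma$ be a parameter along it with
$|d\sigma|\sim|dr|/r^2$. To leading order gravity drops out, and in the gauge
$A_U=0$ the field $\psi=r\phi$ satisfies
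\begin{equation}\label{eq:asym}
D_\sigma\pa_U\psi=-iQ\psi,\qquad \pa_UQ=\Im(\overline\psi\,\pa_U\psi),\qquad
(\psi,Q)|_{U=0}=(c(\sigma),0).
\end{equation}
The function $c$ is the amplitude of a long wave moving in the opposite direction.
We call this wave the \emph{pump}. It is at our disposal, and at a large radius its
derivatives are very small.

\subsubsection{The linear regime}

If $c$ is real and very large, then $\Re\pa_U\psi$ does not change, while
$\chi=\Im\psi$ solves the Klein--Gordon equation $\chi_{U\sigma}+c^2\chi=0$. This
equation is dispersive. A short pulse of given energy can therefore be obtained
from a long wave train, which is small in $L^p$ if $p>2$. We collect the facts
about this equation in \textbf{Section~\ref{sec:lin}}. In
\textbf{Section~\ref{sec:bh}} we let a pump compress an incoming wave train, and
show that the resulting pulse collapses. The stability statement is proved in
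\textbf{Section~\ref{sec:energy}}.

\subsubsection{The nonlinear regime}

If $c$ is moderate and $\chi$ oscillates rapidly, then $\rho=|\psi|$ responds on
average according to $\rho_{U\sigma}=-\rho\chi^2$. A decreasing ramp forms in
$\rho$, and the massive wave $\chi$ loses its energy by sliding down the ramp. The
energy ends up in a \emph{longer} wave, which a pump of a different phase can make
massive in turn. \textbf{Proposition~\ref{prop:conv}} shows that a suitable pump
achieves this conversion with a small loss. It is the main estimate behind
Theorem~\ref{thm:bondi}, and it is iterated in \textbf{Section~\ref{sec:iter}}.

\subsection{Further relations to other work}

The stability of Minkowski space in vacuum is due to Christodoulou and Klainerman
\cite{CK93}; see \cite{LR10} for wave coordinates. The decay assumptions were
lowered by Bieri \cite{B10}, and to any positive power of $r$ by D.~Shen
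\cite{DS23}. For \eqref{eq:EMKG} with faster decay than here, small data global
existence was proved by Chae \cite{Ch03} in spherical symmetry and by Kauffman and
Lindblad \cite{KL23} in general. On a flat background, decay and scattering for
weighted data are treated in \cite{CKL19,YY18,He20,DMWY23}. We use the Bondi
hierarchy of \cite{C86} and the extension principle of Kommemi \cite{K13}. Our
criterion for collapse is a simple relative of those in \cite{C91,AL22}.

Energy that lags behind the light cone was isolated by R.~Shen \cite{RS18} for
radial defocusing wave equations. In the cubic case he showed that it can only lie
at $t-r\ge t^{1/2-}$, and that it is absent for data decaying faster than
$r^{-3/4}$. The same exponents appear in Theorem~\ref{thm:bondi}. The linear
mechanism is the chirped pulse compression of optics \cite{SM85}, known in analysis
as dispersive blow-up \cite{BS93}. The nonlinear mechanism is suggested by the
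depletion of a laser pulse by its wake \cite{TD79}, and by the mass loss of a scalar
charge \cite{BHP02}.

\section{Energy estimates and global existence}\label{sec:energy}

\subsection{The reduced equations}

With $\lambda=r_v$, $\nu=r_u$ and $\psi=r\phi$ we have $\mu=1+4\lambda\nu/\Omega^2$,
and \eqref{eq:EMKG} gives
\begin{gather}
r_{uv}=-\tfrac14k\Omega^2W,\qquad W:=\frac{2M}{r^2}-\frac{Q^2}{r^3},\label{eq:ruv}\\
\pa_u\frac{\nu}{\Omega^2}=-\frac{kr|D_u\phi|^2}{\Omega^2},\qquad
\pa_v\frac{\lambda}{\Omega^2}=-\frac{kr|D_v\phi|^2}{\Omega^2},\label{eq:ray}\\
D_uD_v\psi=\Big(\frac{r_{uv}}r+\frac{i\Omega^2Q}{4r^2}\Big)\psi,\qquad
D_vD_u\psi=\Big(\frac{r_{uv}}r-\frac{i\Omega^2Q}{4r^2}\Big)\psi,\label{eq:wave}\\
Q_u=\Im(\overline\psi D_u\psi),\qquad Q_v=-\Im(\overline\psi D_v\psi),\label{eq:Q}\\
M_u=\frac{\nu Q^2}{2r^2}+\frac{1-\mu}{2\nu}r^2|D_u\phi|^2,\qquad
M_v=\frac{\lambda Q^2}{2r^2}-\frac{2\nu}{\Omega^2}r^2|D_v\phi|^2.\label{eq:M}
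\end{gather}
At the centre $r=\psi=Q=\mu=0$ and $\nu=-\lambda$. By a solution we mean a solution
of the reduced equations that is smooth in $(u,v)$ up to the centre. There are two
scalings. In general we may replace
\begin{equation}\label{eq:S1}
(u,v,r,M,k)\quad\text{by}\quad(\Lambda u,\Lambda v,\Lambda r,M/\Lambda,\Lambda^2k),
\end{equation}
keeping $\psi,Q,\Omega$. If $\psi$ is real and $A=0$, we may also replace
\begin{equation}\label{eq:S2}
(\psi,M,k)\quad\text{by}\quad(\Lambda\psi,\Lambda^2M,k/\Lambda^2).
\end{equation}

Until the end of Section~\ref{sec:bh} we use the gauge $A_v=0$, with $A_u=0$ at the
centre, and write $\xi=\psi_v$. On each outgoing cone the pair $Y=(\lambda,\xi)$
determines everything. With integrals in $v$ taken from the centre,
\begin{equation}\label{eq:hier}
\begin{gathered}
r=\int\lambda,\qquad \psi=\int\xi,\qquad \theta:=r\phi_v=\xi-\lambda\phi,\qquad
Q=-\int\Im(\overline\psi\xi),\\
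\kappa:=\frac{\Omega^2}{4\lambda}=\lambda(u,u)\exp\int\frac{k|\theta|^2}{r\lambda},\qquad
\kappa M=\int\kappa\Big(\frac{\lambda Q^2}{2r^2}+\frac{|\theta|^2}{2\lambda}\Big),\qquad
A_u=-\int\frac{\Omega^2Q}{2r^2},
\end{gathered}
\end{equation}
and the evolution equations are
\begin{equation}\label{eq:evol}
\pa_u\lambda=-\tfrac14k\Omega^2W,\qquad
\pa_u\xi=-iA_u\xi-\tfrac14k\Omega^2W\phi+\frac{i\Omega^2Q}{4r}\phi .
\end{equation}

\begin{lemma}\label{lem:local}
Given $G$ on $[0,v_1]$ there is a unique solution for $v\le v_1$ and small $u$. It
can be continued in $u$ as long as $\lambda^{-1}$, $Y$ and $Y_v$ stay bounded.
\end{lemma}

\begin{proof}
Write \eqref{eq:evol} as $\pa_uY=\mathcal N(Y)$, let $z=v-u$ and $j\ge1$. The
averages $f\mapsto z^{-l-1}\int_0^zf\,z'^{\,l}dz'$ are bounded on $C^j$. If $f_1,f_2$
vanish at $z=0$, then
$\|f_1f_2/z\|_{C^j}\le C_j\sum_{l=1}^j\|f_1\|_{C^l}\|f_2\|_{C^{j+1-l}}$. This follows
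from the Leibniz rule and $z\,\pa^j(f_1/z)=\pa^jf_1-j\pa^{j-1}(f_1/z)$. Hence if
$Y\in C^j$ and $\lambda>0$, then in turn $r/z$, $\phi$, $\theta$, $Q/z^2$,
$|\theta|^2/z$, $\kappa$, $M/z^2$ and $A_u$ belong to $C^j$. So $\mathcal N$ is
locally Lipschitz on $C^j[u,v_1]$, uniformly in $u$. For $j\ge2$ its norm is at most
$C(1+\|Y\|_{C^j})$, where $C$ depends on $\|Y\|_{C^{j-1}}$ and $\min\lambda$. Picard
iteration and Gr\"onwall's inequality give existence, uniqueness and the
continuation criterion. Smoothness in $u$ follows by differentiating
\eqref{eq:evol}.

It remains to check the equations that were not imposed. By \eqref{eq:hier} and
\eqref{eq:evol} the functions $\nu+\kappa(1-2kM/r)$ and
$Q_u-\Im(\overline\psi D_u\psi)$ are independent of $v$, and they vanish at the
centre. Thus the matter equations hold, and so do the $uv$ and $vv$ components of
the Einstein equations. The difference $E$ of the two sides of the Einstein
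equations is then divergence free. The $v$ component of this identity shows that
the angular part of $E$ vanishes. The $u$ component gives $\pa_v(r^2E_{uu})=0$, and
$r^2E_{uu}$ vanishes at the centre.
\end{proof}

\subsection{Global existence for data of small mass}

\begin{prop}\label{prop:global}
There is $k_0>0$ with the following property. Let $k\le k_0$, and suppose that on
$[0,v_1]$
\begin{equation}\label{eq:adm}
\cE:=\int_0^{v_1}\Big(|G'|^2+\frac{Q^2}{v^2}\Big)dv\le1,\qquad |G'|+|G''|\le1 .
\end{equation}
Then the solution exists for $0\le u\le v\le v_1$ and satisfies \eqref{eq:close}.
With absolute constants,
\begin{gather}
|2\lambda-1|+|2\nu+1|+|\Omega^2-1|+|\lambda_v|+\mu\lesssim k,\qquad
0\le M\le\cE,\qquad|Q|\lesssim r,\label{eq:ga}\\
r|\phi|^2+\int_0^v\Big(r^2|D_u\phi|^2+\frac{Q^2}{r^2}+|\phi|^2\Big)du
+\int_u^{v_1}\Big(r^2|D_v\phi|^2+\frac{Q^2}{r^2}\Big)dv\lesssim\cE.\label{eq:gb}
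\end{gather}
If $G$ is real, then $Q=A=0$ and
\begin{equation}\label{eq:gc}
|\psi_v-G'(v)|+|\psi_{vv}-G''(v)|+|\psi_u+G'(u)|\lesssim k .
\end{equation}
\end{prop}

\begin{proof}
We make the bootstrap assumption
\[
|2\lambda-1|+|2\nu+1|+|\lambda_v|+\mu\le1/10,\qquad|\xi|+|\xi_v|\le B,
\]
where $B$ is a large absolute constant and $k_0$ is small depending on $B$. On
$u=0$ it holds by \eqref{eq:hier}, since there $|\theta|\le\min(v,2)$ and
$\int|\theta|^2=\int|G'-G/v|^2\le\int|G'|^2$. The last inequality also gives
$M(0,v)\le\cE$.

Under the assumption $\Omega\sim1$ and $r\sim v-u$. By \eqref{eq:M}, $M$ increases
in $v$ and decreases in $u$. This gives $0\le M\le\cE$ and the bounds for
$D\phi$ and $Q$ in \eqref{eq:gb}. The bounds for $\phi$ follow from
$\pa_u(r|\phi|^2)+\frac12|\nu||\phi|^2\le2r^2|D_u\phi|^2/|\nu|$ and
$|G|^2\le v\cE$. Since $|Q_v|\le r|\phi||\theta|$, we get $|Q|\lesssim r$.

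Next, $|\phi|\lesssim B$, and $\pa_v(r\theta)=r\xi_v-\lambda_v\psi$ gives
$|\theta|\lesssim B\min(r,1)$. Hence
\[
|Q_v|\le C_B\min(r^2,r^{1/2}),\quad |Q|\le C_B\min(r^3,r),\quad
M_v\le C_B\min(r^2,1),\quad M\le C_B\min(r^3,1).
\]
Therefore $|W|\le C_B(1+r)^{-2}+Q^2/r^2$ and $|W|/r+|W_v|\le C_B(1+r)^{-3/2}$. Also
$|\pa_v\log\Omega^2|=|\lambda_v+k|\theta|^2/r|/\lambda\le1$. It follows that
\begin{equation}\label{eq:ruvint}
\mu+\int|r_{uv}|\,dv+\int\big(|r_{uv}|+|r_{uv}|/r+|\pa_vr_{uv}|\big)du\le kC_B .
\end{equation}
This proves \eqref{eq:ga} and improves the first assumption.

By \eqref{eq:wave}, \eqref{eq:gb} and \eqref{eq:ruvint},
$|\xi|\le1+kC_B+C\int|\phi||Q|r^{-1}du\le C$, with $C$ independent of $B$. So
$|\phi|+|\theta|\le C$ and $|Q|\le Cr^2$, and with \eqref{eq:gb} we get
$\int|Q|r^{-2}du\le C$. Commuting \eqref{eq:wave} with $\pa_v$ gives
\[
|D_u\xi_v|\le C\Big(|\pa_vr_{uv}|+\frac{|r_{uv}|}r+\frac{|Q||\phi|}r+|\phi|^2
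+\frac{|Q|}{r^2}\Big).
\]
Thus $|\xi_v|\le C$. This improves the second assumption, and
Lemma~\ref{lem:local} gives existence. For real $G$ we have
$\psi_{uv}=r_{uv}\phi$, and $\psi_u=-\psi_v$ at the centre, so \eqref{eq:gc}
follows from \eqref{eq:ruvint}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
For $p\le2$ the Sobolev embedding bounds $\|G'\|_{L^2}$ and $\|G'\|_{C^1}$ by
$C\|G\|_{3,p}$. Since $|Q|\le v\|G'\|_{L^2}^2$, the function $Q/r$ is small in
$L^p\cap L^\infty$, hence in $L^2$. After a fixed scaling \eqref{eq:S1} we have
$k=k_0$, and \eqref{eq:adm} holds for every $v_1$ if $\ve_0$ is small.
\end{proof}

\section{The linear asymptotic system}\label{sec:lin}

On $L^2(0,L)$ let $Ih(x)=\int_0^xh$ and $S(s)=e^{-sI}$. Thus $\chi=IS(s)h$ solves
$\chi_{xs}+\chi=0$ with $\chi|_{x=0}=0$. The restriction of $S(s)h$ to $(0,x)$
depends only on the restriction of $h$.

\begin{lemma}\label{lem:S}
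Let $h,f$ be real and $s>0$. Then $S(s)$ is a contraction, and
\begin{equation}\label{eq:Sflux}
\int_0^xS(s)h\cdot S(s)f=\int_0^xhf-\int_0^s\big(IS(s')h\big)(x)\,\big(IS(s')f\big)(x)\,ds'.
\end{equation}
Moreover $\|IS(s)h\|^2\le L\|h\|^2/s$. If $f\in H^1$ and $f(0)=0$, then $S(s)f$
vanishes at $0$ and $(S(s)f)'=S(s)f'$.
\end{lemma}

\begin{proof}
The identity follows from $\pa_s(Sh\,Sf)+\pa_x(ISh\,ISf)=0$. With $f=h$ it shows
that $S$ is a contraction and that $\int_0^s\|IS(s')h\|^2ds'\le L\|h\|^2$. Since
$S$ commutes with $I$, this integrand is nonincreasing, and $Sf=ISf'$.
\end{proof}

\begin{lemma}[Compression]\label{lem:chirp}
Let $f_0\in C_c^\infty(0,1)$ be real, let $\ve,\delta>0$, $0<\gamma<1/2$ and
$N\ge0$. There are $s>0$, $x_0\ge2$ and a real $h\in C_c^\infty(0,2x_0)$ with
$\int h=0$, such that
\[
|\pa^jh(x)|\le\ve\langle x-x_0\rangle^{-\gamma}\quad(j\le N),\qquad
\|S(s)h-f_0(\cdot-x_0)\|_{H^2(0,2x_0)}\le\delta .
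\]
\end{lemma}

\begin{proof}
Choose a real $f$ with $\hat f\in C_c^\infty(\mathbb R\setminus\{0\})$ and
$\|f-f_0\|_{H^2}\le\delta/2$. Define $X(\sigma,x)$ by
$\hat X(\sigma,\tau)=(i\tau)^{-1}e^{(s-\sigma)/(i\tau)}\hat f(\tau)$. It is real and
Schwartz in $x$, solves $X_{x\sigma}+X=0$, and $X_x(s,\cdot)=f$. The phase
$x\tau-s/\tau$ has second derivative of size $s$, and no critical point on the
support of $\hat f$ if $|x|\ge Cs$. Hence $|\pa_x^jX(0,x)|\le C_js^{-1/2}$
everywhere, and $|\pa_x^jX(0,x)|\le C_j/|x|$ for $|x|\ge Cs$. So for $s\ge1$
\[
|\pa_x^jX(0,x)|\le C_js^{\gamma-1/2}\langle x\rangle^{-\gamma}.
\]
Take $\eta\in C_c^\infty(0,2)$ equal to $1$ near $1$, and set
$h_\sigma=\pa_x\big(\eta(x/x_0)X(\sigma,x-x_0)\big)$ and $h=h_0$. The first bound
holds for large $s$, uniformly in $x_0\ge2$. Fix such an $s$. Then
\[
\pa_\sigma h_\sigma+Ih_\sigma=x_0^{-1}\eta'(x/x_0)X_\sigma(\sigma,x-x_0)
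\]
vanishes near $x=0$ and tends to zero in $H^2$ as $x_0\to\infty$, uniformly for
$0\le\sigma\le s$. By Duhamel's formula and Lemma~\ref{lem:S}, $S(s)h-h_s\to0$ in
$H^2(0,2x_0)$. Finally $h_s-f(\cdot-x_0)\to0$ in $H^2$.
\end{proof}

\section{The formation of trapped surfaces}\label{sec:bh}

We now prove Theorem~\ref{thm:main}(ii). By \eqref{eq:S1} we may assume $k=k_0$.

\subsection{A pump crossing an incoming wave}

Fix a real $G_0\in C_c^\infty(1,2)$ with $\int G_0(y)^2(4-y)^{-2}dy=1$. Given $s>0$,
$L\ge2$ and a real $h\in C_c^\infty(0,L)$ with $\int h=0$, consider the data
\begin{equation}\label{eq:GL}
G(v)=(s\Lambda)^{1/2}G_0(v/\Lambda)+i(Ih)(v-4\Lambda),
\end{equation}
where $Ih$ is extended by zero. The two terms have disjoint supports, so the
initial charge vanishes. The first term passes through the centre and then crosses
the second as an outgoing wave.

\begin{prop}\label{prop:cross}
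For large $\Lambda$ the solution with data \eqref{eq:GL} exists for
$u\le3\Lambda$, $v\le4\Lambda+L$. Let $\tilde G$ be the datum it induces on the cone
$u=3\Lambda$, as a function of $\tilde v=2r$, and let
$\tilde v_1=2r(3\Lambda,4\Lambda)$. Then $\tilde v_1=\Lambda+O(1)$, and as
$\Lambda\to\infty$ we have on $[0,\tilde v_1+L-1]$
\[
\big\|\tilde G'-i(S(s)h)(\cdot-\tilde v_1)\big\|_{L^2\cap C^1}
+\|Q/r\|_{L^2}\to0,
\]
where $S(s)h$ is extended by zero to the left.
\end{prop}

\begin{proof}
Constants may depend on $s,h,L$. For $v\le4\Lambda$ the solution is real. By
\eqref{eq:S1} and \eqref{eq:S2} it is a rescaling of the solution whose datum is a
small multiple of $G_0$, with gravitational constant $O(\Lambda^{-1})$. So
Proposition~\ref{prop:global} gives $Q=A=0$ and $M=O(1)$. It also shows that
$2\lambda$, $-2\nu$ and $2\kappa$ are $1+O(\Lambda^{-1})$, that
$\lambda_v=O(\Lambda^{-2})$, and that
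\[
|\xi|+|\xi_v|=O(\Lambda^{-3/2})\quad(2\Lambda\le v\le4\Lambda),\qquad
\psi(u,4\Lambda)=c(u)+O(\Lambda^{-1/2}),
\]
where $c(u)=-(s\Lambda)^{1/2}G_0(u/\Lambda)$.

In the strip $0\le x=v-4\Lambda\le L$, $0\le u\le3\Lambda$, all the following
bounds are meant in $C^1_x$. Assume that $\|\xi\|\le B$ and
$\|2\lambda-1\|\le\Lambda^{-1/2}$. Integrating \eqref{eq:hier} from $x=0$ we find
\begin{gather*}
2r=4\Lambda-u+O(1),\qquad\psi=c+O(1),\qquad Q=-c\,I\Im\xi+O(1),\\
\Omega^2=1+O(\Lambda^{-1/2}),\qquad M=O(1),\qquad A_u=O(\Lambda^{-3/2}),\qquad
W=O(\Lambda^{-2}).
\end{gather*}
Hence \eqref{eq:evol} becomes
\[
\pa_u\lambda=O(\Lambda^{-2}),\qquad
\pa_u\xi=-i\frac{c^2}{(4\Lambda-u)^2}\,I\Im\xi+O(\Lambda^{-3/2}).
\]
The integral of $c^2(4\Lambda-u)^{-2}$ over $[0,3\Lambda]$ is $s$, and $I$ is bounded
on $C^1[0,L]$. So $2\lambda=1+O(\Lambda^{-1})$ and
$\xi=iS(\sigma(u))h+O(\Lambda^{-1/2})$, where $\sigma(u)$ increases from $0$ to $s$.
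This closes the bootstrap for $B$ large, and Lemma~\ref{lem:local} gives existence.
On $u=3\Lambda$ we have $c=0$, so $Q=O(1)$ in the strip, and
$\tilde G'=\xi/(2\lambda)$. The statement follows.
\end{proof}

\subsection{Collapse of a short pulse}

We use the following extension principle of Kommemi \cite{K13}. Suppose that a
closed characteristic rectangle, minus its future vertex, lies in the maximal
development. If $r$ is bounded there above and below by positive constants, and
$\int\Omega^2du\,dv<\infty$, then the vertex lies in the development as well.

\begin{lemma}\label{lem:collapse}
There are $\ell,\delta\in(0,1)$ and $v_*$ with the following property. Let
$v_1\ge v_*$, suppose that $G$ satisfies \eqref{eq:adm} on $[0,v_1]$ with
$\cE\le\delta^2$, and that $3/4\le\int_{v_1}^{v_1+\ell}|G'|^2\le2$. Then the
development of $G|_{[0,v_1+\ell]}$ contains a trapped sphere.
\end{lemma}

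\begin{proof}
For $v\le v_1$ we have Proposition~\ref{prop:global}. On the initial cone
$|G|^2\le3v$ and $|Q|\le3v$. So for $\ell$ small and $v_*$ large, \eqref{eq:hier} and
\eqref{eq:M} give
\[
2/3\le M(0,v_1+\ell)\le3,\qquad
\kb:=\frac{\Omega^2}{4|\nu|}=\frac{\lambda}{1-\mu}\le1\quad\text{on }u=0,\ v\ge v_1 .
\]
Define $u_1$ by $r(u_1,v_1)=k/2$, and let
$\mathcal D=[0,u_1]\times[v_1,v_1+\ell]$. Suppose that $\lambda\ge0$ on the part of
$\mathcal D$ that lies in the development. There \eqref{eq:ray} shows that $\nu<0$
and that $\kb$ decreases in $u$. Hence $\mu\le1$, and \eqref{eq:M} gives
\[
0\le M\le3,\qquad 0\le\lambda\le\kb\le1,\qquad\int_{v_1}^vr^2|D_v\phi|^2dv\le6 .
\]
Let a subscript $1$ denote the value at $(u,v_1)$. Then $k/2\le r_1\le r\le r_1+\ell$.
Integrating in $v$, with constants depending on $k$,
\[
|\phi|\le|\phi_1|+C\ell^{1/2}/r,\qquad
|Q|\le|Q_1|+C\ell^{1/2}\big(r|\phi_1|+\ell^{1/2}\big)\le Cr .
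\]
Thus $\pa_v\log|\nu|=k\kb W$ is bounded, so $|\nu|\sim1$ and $\Omega^2\le C$. By the
extension principle all of $\mathcal D$ lies in the development. Next,
\eqref{eq:wave} gives $D_v(rD_u\phi)=-\nu D_v\phi-i\Omega^2Q\phi/(4r)$, so
\[
r|D_u\phi|\le(r|D_u\phi|)_1+C\ell^{1/2}/r+C\ell|\phi_1| .
\]
We insert these bounds into \eqref{eq:M} and use \eqref{eq:gb} on $v=v_1$. This gives
\[
M(u_1,v_1+\ell)\ge2/3-C(\delta^2+\ell)\ge1/2
\]
if $\delta$ and $\ell$ are small. Then $\mu(u_1,v_1+\ell)\ge k/(k/2+\ell)>1$, a
contradiction. So $\lambda<0$ at some point of the development in $\mathcal D$, and
$\nu<0$ there by \eqref{eq:ray}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}(ii)}

It suffices to prove \eqref{eq:ptw}, since we may take $\gamma>1/p$. Let
$\ell,\delta$ be as in Lemma~\ref{lem:collapse}, and let $f_0\in C_c^\infty(0,\ell)$
be real with $\|f_0\|_{L^2}=1$. Apply Lemma~\ref{lem:chirp} with $\delta/100$ in
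place of $\delta$ to obtain $s,x_0,h$. Define $G$ by \eqref{eq:GL} with $L=2x_0$.
The derivatives of the first term of $G$ are $O(\Lambda^{-1/2})$, so \eqref{eq:ptw}
holds with $v_0=4\Lambda+x_0$ for large $\Lambda$. By Proposition~\ref{prop:cross},
for large $\Lambda$ the datum $\tilde G$ satisfies the hypotheses of
Lemma~\ref{lem:collapse} with $v_1=\tilde v_1+x_0$. Hence a trapped sphere forms.
\qed

\section{The asymptotic system revisited}\label{sec:conv}

We turn to Theorem~\ref{thm:bondi}. Let $k\le k_0$. We call $G$ \emph{admissible}
on $[0,v_1]$ if it satisfies \eqref{eq:adm} and $\Im(\overline GG')=0$. From now on
we use the gauge $A_u=0$, with $A_v=0$ on $u=0$. Set
\begin{equation}\label{eq:param}
K_n=\exp(e^{\sqrt n}),\qquad R_n=\prod_{j<n}K_j,\qquad v_n=R_n^2K_n^{-1/10}.
\end{equation}
As $n\to\infty$ we have $K_{n+1}=K_n^{1+o(1)}$ and $K_n=R_n^{o(1)}$, and
$\exp(n^C)=K_n^{o(1)}$ for every $C$. We fix a large $n$ and write $K=K_n$. All
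constants are independent of $n$, $k$ and $G$.

\subsection{The rescaled equations}

On $v_n\le v\le v_{n+1}$ we replace $u$ by the retarded coordinate
$x_n=v_n-2r(u,v_n)$. Given $R\in[R_n,R_{n+1}]$ we set
\begin{equation}\label{eq:resc}
U=x_n/R,\qquad\sigma=\mathrm{const}-R^2/v,
\end{equation}
and divide $\psi$ by $R^{1/2}$ and $Q$ by $R$. We keep the names $\psi$ and $Q$, and
put $\zeta=\psi_U$ and $c=R^{-1/2}G$. Norms and inner products without subscript are
those of $L^2(0,1)$ in $U$. Note that $\int|\pa_{x_n}\psi|^2dx_n$ is unchanged by
this scaling.

\begin{lemma}\label{lem:resc}
For admissible $G$ we have on $0\le U\le1$
\begin{gather}
\psi=c+I\zeta,\qquad Q=I\Im(\overline\psi\zeta),\qquad
Q_\sigma=-\Im(\overline\psi D_\sigma\psi),\qquad D_\sigma=\pa_\sigma+2iI(aQ),\label{eq:N1}\\
D_\sigma\zeta=(e-iaQ)\psi,\qquad\pa_UD_\sigma\psi=(e+iaQ)\psi,\label{eq:N2}\\
|a-1|+|e|\le K^{-100},\qquad\sup_\sigma\|\zeta\|\le2,\qquad
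\sup_U\int Q^2d\sigma\le2,\label{eq:N3}
\end{gather}
with real functions $a,e$. Moreover $|x_{n+1}-x_n|\le1$ for $x_n\le R_{n+1}$.
\end{lemma}

\begin{proof}
In the original variables $r\sim v$ on this region. By \eqref{eq:ruv},
\eqref{eq:ga} and \eqref{eq:gb}, the integrals of $|r_{uv}|$ across it in either
null direction are $O(1/v_n)$, and so is $\mu$. Now $\pa r/\pa x_n=-1/2$ on $v=v_n$
and $\lambda=1/2$ on $u=0$. Hence in the coordinates $(x_n,v)$ the functions
$-2\nu$, $2\lambda$ and $\Omega^2$ are $1+O(1/v_n)$. This proves the last statement.
Equations \eqref{eq:wave} and \eqref{eq:Q} become \eqref{eq:N1} and \eqref{eq:N2},
with
\[
a=\frac{\Omega^2v^2}{4r^2}=1+O\Big(\frac{R_{n+1}}{v_n}\Big),\qquad
e=\frac{v^2r_{x_nv}}{Rr}=O\Big(\frac1R\Big).
\]
The other two bounds follow from \eqref{eq:M} and $0\le M\le1$, because
$\int|\phi|^2dx_n=O(R_{n+1}/v_n)$ by \eqref{eq:gb}.
\end{proof}

\subsection{Conversion to a longer wave}

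Let $\epsilon=n^{-2}$, $b=\epsilon^2$, and $K^{2.05}\le T\le K^{2.1}$. Suppose that
$c=b$ just before $\sigma=0$. We continue $c$ by a delayed feedback. With
$\rho=|\psi|$ set
\begin{equation}\label{eq:feed}
\Gamma(U,\sigma)=\int_0^\sigma\frac{Q^2}{\max(\rho,b/2)}\,d\sigma',\qquad
c(\sigma)=b+\int\eta_1(\sigma')\,\|\Gamma(\cdot,\sigma-\sigma')\|_{L^1}\,d\sigma',
\end{equation}
where $\Gamma=0$ for $\sigma\le0$, and $\eta_1\in C_c^\infty(1,2)$ is nonnegative with
integral $1$. The value $c(\sigma)$ depends only on the solution up to $\sigma-1$.
So \eqref{eq:feed} defines a smooth nondecreasing $c$, one unit interval at a time,
as long as $G$ remains admissible. We check this in Section~\ref{sec:iter}. By
\eqref{eq:N3},
\begin{equation}\label{eq:cbound}
0\le\Gamma\le4/b,\qquad b\le c\le b+4/b,\qquad|\pa_\sigma^jc|\le C_j/b .
\end{equation}

\begin{prop}\label{prop:conv}
Suppose that $\zeta_0=\zeta|_{\sigma=0}$ satisfies
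\begin{equation}\label{eq:hyp}
\|I\zeta_0\|\le K^{-0.9},\qquad\int_{1/2}^1|\zeta_0|^2\le2\epsilon,\qquad
m:=\langle\Im\zeta_0,f\rangle\ge1/3,
\end{equation}
for some real $f$ with $f(0)=0$, $\|f\|\le1$ and $\|f'\|\le K^{1.01}$. Then there is
a real $f_*\in C_c^\infty(0,1)$ with
\[
\|f_*\|\le1,\qquad\|f_*'\|\le n^C,\qquad|\langle\zeta(T),f_*\rangle|\ge m-C\epsilon .
\]
\end{prop}

The point is that $f_*$ varies much more slowly than $f$. The part of $\zeta_0$ that
is not seen by $f$ may be rough, and need not be small.

In the proof $X\preceq Y$ means $X\le n^CY$, and $\cO$ denotes a quantity bounded by
$K^{-c_0}$ for some absolute $c_0>0$ and large $n$. Thus $K^{o(1)}\cO=\cO$. We write
\[
y(\sigma)=\|Q(\sigma)\|^2,\qquad\Phi(U,\sigma)=\int_0^\sigma Q^2d\sigma',
\]
so that $\Phi\le2$ and $\int y\,d\sigma\le2$. By \eqref{eq:N1}--\eqref{eq:N3} and
\eqref{eq:cbound} we have $|\psi|+|Q|+|D_\sigma\psi|\preceq1$ and the two
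approximate conservation laws
\begin{equation}\label{eq:cons}
\pa_\sigma|\zeta|^2+\pa_UQ^2=O(K^{-99}|\zeta|),\qquad
\pa_U|D_\sigma\psi|^2+\pa_\sigma Q^2=O(K^{-99}).
\end{equation}

\subsection{Estimates for the charge and for the modulus}

\begin{lemma}\label{lem:y}
We have $\|Q(\sigma)\|_\infty^4\preceq y(\sigma)$ and
$\sup_\sigma y+\sup_U\int_0^T|D_\sigma\psi|^2d\sigma\le K^{-1.8+o(1)}$.
\end{lemma}

\begin{proof}
The first bound follows from $\|Q\|_\infty^2\le2\|Q\|\|Q_U\|$. Initially
$Q=b\Im I\zeta_0+I\Im(\overline{I\zeta_0}\,\zeta_0)$, so $y(0)\le9K^{-1.8}$. The
second law in \eqref{eq:cons} gives
\[
\int_0^\sigma|D_\sigma\psi|^2(U,\sigma')\,d\sigma'+\int_0^UQ^2(U',\sigma)\,dU'
\le y(0)+K^{-90}+\int_0^\sigma c'^2 .
\]
Let $y^*(\sigma)=\sup_{[0,\sigma]}y$. By \eqref{eq:feed}, $0\le c'\le2y^*/b$, so
$c'^2\le(2/b)y^*c'$. Gr\"onwall's inequality and \eqref{eq:cbound} give
$y^*\le(y(0)+K^{-90})e^{8/b^2}$. Since $e^{8/b^2}=K^{o(1)}$, both bounds follow.
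\end{proof}

Where $\rho\ge b/2$ we define $\vt=Q/\rho^2$ and real functions $P,H$ by
\begin{equation}\label{eq:Z}
Z=P+iH=e^{-i\vt}\,\overline\psi\zeta/\rho=e^{-i\vt}(\rho_U+iQ_U/\rho).
\end{equation}
The rotation by $\vt$ removes the leading oscillation of the phase of $\psi$.
Indeed, \eqref{eq:N1} gives $D_\sigma(\psi/\rho)=-i(Q_\sigma/\rho^2)\psi/\rho$, so by
\eqref{eq:N2}, with $\beta=2\vt\rho_\sigma/\rho$,
\begin{equation}\label{eq:PH}
P_\sigma=-Q\rho\sin\vt-\beta H+O(K^{-99}),\qquad
H_\sigma=-Q\rho\cos\vt+\beta P+O(K^{-99}).
\end{equation}
Since $|\rho_\sigma|\le|D_\sigma\psi|$ and $T^{1/2}\le K^{1.05}$, Lemma~\ref{lem:y}
gives
\begin{equation}\label{eq:beta}
\|\vt(\sigma)\|_\infty^4\preceq y(\sigma),\qquad|\vt|\le K^{-0.45+o(1)},\qquad
T^{1/2}\sup_U\|\beta\|_{L^2_\sigma}=\cO .
\end{equation}
In particular $\|\beta Z\|_{L^2_UL^1_\sigma}\le
\sup_U\|\beta\|_{L^2_\sigma}\|Z\|_{L^2_{U,\sigma}}=\cO$. Finally set
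\[
\rb(U,\sigma)=b+\int_U^1\Gamma(U',\sigma)\,dU',\qquad
\Gb(U,\sigma)=\int_0^\sigma\frac{Q^2}{\rb}\,d\sigma' .
\]
The function $\rb$ decreases in $U$, increases in $\sigma$, and equals $b$ at $U=1$.
A subscript $0$ denotes the value at $\sigma=0$.

\begin{lemma}\label{lem:P}
On $[0,1]\times[0,T]$ we have $\rho\ge b/2$, and
\begin{equation}\label{eq:P}
\rho=\rb+\cO,\qquad\Gamma=\Gb+\cO,\qquad|\zeta-Z|\le\cO|\zeta|,\qquad
\big\|\sup_\sigma|P-P_0+\Gamma|\big\|=\cO .
\end{equation}
For $j=1,3$ and $0\le\sigma_1\le\sigma_2\le T$ the function
$q=\int_{\sigma_1}^{\sigma_2}Q^2\rb^{-j}d\sigma$ satisfies
\begin{equation}\label{eq:BV}
\|q\|_\infty+\|q_U\|_{L^1}\preceq1,\qquad\langle P_0,q\rangle=\cO .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:hyp}, $\|I\zeta_0\|_\infty\le2K^{-0.45}$, so $\rho_0=b+\cO$. We argue
on the largest interval on which $\rho\ge b/2$. The argument of $\psi$ vanishes at
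$U=0$, and its derivative in $U$ is $Q_U/\rho^2=\vt_U+2\vt\rho_U/\rho$. So it is
$\cO$, which gives the bound for $\zeta-Z$. In particular $\|IP_0\|_\infty=\cO$.
Next, $Q\rho\sin\vt=(1+O(\vt^2))\Gamma_\sigma$, so \eqref{eq:PH} and
\eqref{eq:beta} give the last bound in \eqref{eq:P}. By \eqref{eq:Z},
$\rho_U=P+O(|\vt||Z|)$. By \eqref{eq:feed} and Lemma~\ref{lem:y},
$c=b+\|\Gamma\|_{L^1}+\cO$. Hence $\rho=c+I\rho_U=\rb+\cO$. This improves the
assumption $\rho\ge b/2$, and it gives $\Gamma=\Gb+\cO$.

For \eqref{eq:BV} we use the first law in \eqref{eq:cons} and integrate by parts in
$\sigma$:
\[
q_U=-\Big[\frac{|\zeta|^2}{\rb^j}\Big]_{\sigma_1}^{\sigma_2}
+j\int_{\sigma_1}^{\sigma_2}\frac{\Gamma Q^2-|\zeta|^2\rb_\sigma}{\rb^{j+1}}\,d\sigma
+\text{error},
\]
where the error is $\cO$ in $L^1$. Since $0\le\rb_\sigma\le2y/b$, we get
$\|q_U\|_{L^1}\preceq1$. Integrating by parts in $U$ and using
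$\|IP_0\|_\infty=\cO$ gives the last statement.
\end{proof}

It follows that at every time
\begin{equation}\label{eq:orth}
\|P\|^2=\|P_0\|^2+\|\Gb\|^2+\cO,\qquad\langle P,\Gb\rangle=-\|\Gb\|^2+\cO .
\end{equation}
In particular $\|\Gb\|\le3$. Also $P^*:=\sup_\sigma|P|$ satisfies
$\|P^*\|\preceq1$. We want to show that $\Gb$ receives the energy seen by $f$. This
energy could instead leave through $U=1$, or move to high frequencies and stay in
$H$. The next two lemmas exclude these possibilities.

\subsection{The energy flux through the end of the interval}

\begin{lemma}\label{lem:flux}
We have $\Phi(1,T)\le C\epsilon$.
\end{lemma}

\begin{proof}
By \eqref{eq:cons} and \eqref{eq:PH},
\[
\pa_\sigma H^2+\pa_UQ^2=2P\frac{Q^2}\rho\big(1+O(\vt^2)\big)+2\beta PH+O(K^{-99}|Z|).
\]
We divide by $\rb^2$ and use $\rb_\sigma\ge0$, $\rb_U=-\Gamma$ and \eqref{eq:P}. The
terms containing $\Gamma$ cancel, and
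\[
\pa_\sigma\frac{H^2}{\rb^2}+\pa_U\frac{Q^2}{\rb^2}\le2P_0\frac{Q^2}{\rb^3}+E,\qquad
\iint|E|\,dU\,d\sigma=\cO .
\]
For the error we used $\Phi\le2$, $\|P^*\|\preceq1$, and
$\iint|\beta PH|\le\|P^*\|\|\beta Z\|_{L^2_UL^1_\sigma}$. Integrate over
$[0,1]\times[\sigma_1,T]$. By \eqref{eq:BV} and $\rb(1,\sigma)=b$,
\begin{equation}\label{eq:esc}
\Phi(1,T)\le\Phi(1,\sigma_1)+\int_0^1\frac{b^2}{\rb^2}H^2(U',\sigma_1)\,dU'+\cO .
\end{equation}
Since $\|\Gb\|\le3$, there is $U\in[1/2,1]$ with $\Gb(U,T)\le5$. Let $\sigma_1$ be
the first time at which $\rb(U,\sigma_1)=\epsilon$, and let $\sigma_1=T$ if there is
none. Then $\Phi(U,\sigma_1)\le\epsilon\Gb(U,\sigma_1)\le5\epsilon$. The first law in
\eqref{eq:cons} on $[U,1]$, together with \eqref{eq:hyp}, gives
\[
\Phi(1,\sigma_1)+\int_U^1|\zeta|^2(U',\sigma_1)\,dU'\le7\epsilon+\cO .
\]
If $\sigma_1=T$ we are done. Otherwise, at time $\sigma_1$ we have
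$b^2/\rb^2\le\epsilon^2$ on $[0,U]$ and $b^2/\rb^2\le1$ on $[U,1]$. So
\eqref{eq:esc} gives $\Phi(1,T)\le7\epsilon+4\epsilon^2+\cO$.
\end{proof}

\subsection{The energy at high frequencies}

For $\Xi\ge1$ let $\cJ h(U)=\int_0^Ue^{-\Xi(U-U')}h(U')\,dU'$, and set $w=\cJ H$.
Then $w_U+\Xi w=H$ and $w(0)=0$, so
\begin{equation}\label{eq:split}
\|H\|^2=\|w_U\|^2+\Xi^2\|w\|^2+\Xi\,w(1)^2 .
\end{equation}
We think of $w_U$ and $\Xi w$ as the parts of $H$ above and below frequency $\Xi$.
The same identity shows that $\pa_U\cJ$ and $\Xi\cJ$ are contractions on $L^2$. The
operator $\Xi\cJ$ is also a contraction on $L^\infty_U$ and on
$L^\infty_UL^2_\sigma$, and $|\cJ h|\le\|h\|$.

\begin{lemma}\label{lem:high}
There is $1\le B\preceq1$, independent of $\Xi$, such that for $0\le\tau\le T$
\[
\|w_U(\tau)\|^2\le\|w_U(0)\|^2+B\tau^{1/2}/\Xi+\cO,\qquad
\Xi\|w(\tau)\|\le B\,\Xi\,y(\tau)^{1/2}+\cO .
\]
\end{lemma}

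\begin{proof}
Let $\chi=\rho\sin\vt$. By \eqref{eq:Z},
\[
\chi_U=H+h_1,\qquad h_1=2\rho_U(\sin\vt-\vt\cos\vt),\qquad|h_1|\le|\vt|^3|Z| .
\]
Hence $w=\chi-\Xi\cJ\chi-\cJ h_1$. As $|\chi|\preceq|Q|$ and $\|h_1\|=\cO$, the second
bound follows. By \eqref{eq:beta} and $\int y\le2$ we also get
\begin{equation}\label{eq:w}
\|h_1\|_{L^2_{U,\sigma}}\preceq1,\qquad
\sup_U\big\||\chi|+|w|\big\|_{L^2_\sigma}\preceq1,\qquad
\big\||\chi|+|w|\big\|_\infty\preceq\|\vt\|_\infty\ \text{ at each time}.
\end{equation}
Write $Q\rho\cos\vt=V\chi$ with $V=\rho^2\vt\cot\vt>0$. Then $V\preceq1$ and
$|V_U|\preceq|P|+|\vt||Z|$. So \eqref{eq:w} gives
\begin{equation}\label{eq:VU}
\big\|V_U(|\chi|+|w|)\big\|_{L^2_{U,\sigma}}\preceq\|P^*\|
+\Big(\int\|\vt\|_\infty^4\,d\sigma\Big)^{1/2}\preceq1 .
\end{equation}
Since $VH=(\pa_U+\Xi)(Vw)-V_Uw$, we have
\[
\pa_U\cJ(V\chi)=\cJ\pa_U(V\chi)=Vw+\cJ\big(V_U(\chi-w)+Vh_1\big).
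\]
Moreover $-2\langle w_U,Vw\rangle\le\langle V_Uw,w\rangle\le2\|V_Uw\|/\Xi$. We apply
$\pa_U\cJ$ to the equation for $H$ in \eqref{eq:PH} and pair with $w_U$. This gives
\[
\frac d{d\sigma}\|w_U\|^2\le\frac C\Xi\Big(\big\|V_U(|\chi|+|w|)\big\|+\|Vh_1\|\Big)
+C\|\beta P\|+CK^{-99}.
\]
Integrate over $[0,\tau]$ and use the Cauchy--Schwarz inequality. The first term is
controlled by \eqref{eq:w} and \eqref{eq:VU}. The second contributes at most
$CT^{1/2}\sup_U\|\beta\|_{L^2_\sigma}\|P^*\|=\cO$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:conv}}

Let $J=2B^4/\epsilon^4\preceq1$. Since $\int y\le2$, there is
$\tau\in[e^{-J}T,T]$ with $\tau y(\tau)\le2/J$. Take $\Xi=B\tau^{1/2}/\epsilon$. As
$e^J=K^{o(1)}$, we have $\Xi\ge K^{1.02}$. By Lemma~\ref{lem:high},
\[
\|H(\tau)\|^2\le\big(\|w_U(\tau)\|+\Xi\|w(\tau)\|\big)^2\le\|w_U(0)\|^2+C\epsilon .
\]
On the other hand, by \eqref{eq:split} and $|f(1)|^2\le2K^{1.01}$,
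\[
m=\langle H_0,f\rangle+\cO
=\Xi\langle w_0,f\rangle+w_0(1)f(1)-\langle w_0,f'\rangle+\cO\le\Xi\|w_0\|+\cO .
\]
Using \eqref{eq:split} again, $\|H_0\|^2-\|H(\tau)\|^2\ge m^2-C\epsilon$. The first
law in \eqref{eq:cons} and \eqref{eq:orth} give
\[
\|\Gb(\tau)\|^2=\|H_0\|^2-\|H(\tau)\|^2-\Phi(1,\tau)+\cO .
\]
By Lemma~\ref{lem:flux}, and since $\Gb$ increases in $\sigma$, we obtain
$\|\Gb(T)\|\ge m-C\epsilon$. Let $q=\Gb(T)/\|\Gb(T)\|$. By \eqref{eq:P} and
\eqref{eq:orth}, $|\langle\zeta(T),q\rangle|\ge m-C\epsilon$. Let $f_*$ be the
mollification at scale $\delta$ of the restriction of $q$ to $[2\delta,1-2\delta]$.
Then $\|f_*\|\le1$ and $\|f_*'\|\le C/\delta$, and $\|f_*-q\|\preceq\delta^{1/2}$ by
\eqref{eq:BV}. Taking for $\delta$ a large negative power of $n$ completes the
proof. \qed

\section{Solutions with positive final Bondi mass}\label{sec:iter}

Let $\mathcal F_n$ be the set of real $f\in H_0^1(0,R_n)$ with
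\[
\int f=0,\qquad\|f\|_{L^2}\le1,\qquad\|f'\|_{L^2}\le K_n^{1/200}/R_n .
\]
In the original variables, let $\zeta_n=\pa\psi/\pa x_n$ on the cone $v=v_n$, and
\[
m_n=\max_{f\in\mathcal F_n}\Big|\int\zeta_nf\,dx_n\Big| .
\]
Thus $m_n^2$ measures the outgoing energy at wavelength about $R_n$.

\begin{prop}\label{prop:step}
Let $n$ be large. Suppose that $G$ is admissible on $[0,v_n]$, vanishes near $v_n$,
and satisfies $\int|G'|^2\le1-3v_n^{-1/3}$ and $m_n\ge1/2$. Then $G$ has an
admissible extension to $[0,v_{n+1}]$ that vanishes near $v_{n+1}$, such that
$\int|G'|^2\le1-3v_{n+1}^{-1/3}$, $m_{n+1}\ge m_n-Cn^{-2}$, and
\begin{equation}\label{eq:Gbound}
|(v\pa_v)^jG|\le C_jK_n^{C_j}v^{1/4}\qquad\text{on }[v_n,v_{n+1}],\quad j\ge0 .
\end{equation}
\end{prop}

\begin{proof}
We define $c$ on consecutive intervals, in the variables \eqref{eq:resc}. Up to one
constant phase it will always be real or purely imaginary, and it will satisfy
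$|\pa_\sigma^jc|\le C_jK^{4+7j}$. Now $v\pa_v=(R^2/v)\pa_\sigma$, with
$R^2/v\le K^{2.1}$ and $R\le K^2v_n^{1/2}$. So these bounds imply \eqref{eq:Gbound}.
In particular $|G'|+|G''|\le v^{-2/3}$ on $[v_n,v_{n+1}]$. Hence $G$ is admissible at
every stage and has the stated energy, and Lemma~\ref{lem:resc} applies throughout.

Start with $R=R_{n+1}$. After a constant rotation of the phase, at $v=v_n$ we have
$\langle\Im\zeta,f\rangle=m_n$ for a real $f$ that is supported in $[0,1/K]$ and
satisfies
\[
\|f\|\le1,\qquad\|If\|\le1/K,\qquad\|f'\|\le K^{1.005}.
\]

\paragraph{Removal of the lowest frequencies.}
Fix a real $\eta_0\in C_c^\infty(0,1)$ with $\int\eta_0^2=1$, and let
$c=K^4\eta_0(K^{6.1}\sigma)$. Then $\int c^2d\sigma=s:=K^{1.9}$. By \eqref{eq:N1} and
\eqref{eq:N3}, $\psi=c+O(1)$ and $Q=c\,I\Im\zeta+O(1)$. So
\[
\zeta_\sigma=-ic^2I\Im\zeta+O(K^4)\qquad\text{in }L^2 .
\]
By Lemma~\ref{lem:S}, at the end of this pump $\Re\zeta$ is unchanged and
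$\Im\zeta$ has been replaced by $S(s)\Im\zeta$, up to $O(K^{-2})$ in $L^2$. We then
apply the same pump multiplied by $i$, which acts in the same way on $\Re\zeta$. The
result is $\zeta^1=S(s)\zeta+O(K^{-2})$, and
$\|I\zeta^1\|\le3K^{-0.95}$ by Lemma~\ref{lem:S}.

Since $\|\zeta^1\|\le2$, there is an integer $l\in[n,n+4n^2]$ such that the integral
of $|\zeta^1|^2$ over $[2^{-l-1},2^{-l}]$ is at most $\epsilon$. Note that
$2^l=K^{o(1)}$. The flux $\Psi(U)=\int_0^s(IS(s')f)^2(U)\,ds'$ is nonincreasing for
$U\ge1/K$, by \eqref{eq:Sflux}, and $\int_0^1\Psi\le s\|If\|^2\le K^{-0.1}$. Hence
$\Psi(2^{-l})=\cO$. Using \eqref{eq:Sflux} once more, with the Cauchy--Schwarz
inequality,
\[
\int_0^{2^{-l}}\Im\zeta^1\cdot S(s)f\,dU=m_n+\cO .
\]

\paragraph{Conversion.}
We now change to $R=2^{-l}R_{n+1}$ in \eqref{eq:resc}. By \eqref{eq:param} the
interval of $\sigma$ that remains until $v=v_{n+1}$ has length
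$4^{-l}K^{2.1}(1-o(1))$. We divide it into three parts, of lengths $K^{-2}$, $T$ and
$K^{-2}$, so that $K^{2.05}\le T\le K^{2.1}$. On the first part we raise $c$ smoothly
from $0$ to $b$. On the second we use \eqref{eq:feed}. On the third we multiply the
function \eqref{eq:feed} by a smooth cutoff that vanishes near the end. On the first
and third parts $\|\zeta_\sigma\|\preceq1$, so there $\zeta$ changes by
$\preceq K^{-2}$.

The change of $R$ increases $\|I\zeta\|$ by at most the factor $2^l$, and it does not
increase $\|f'\|$. Hence \eqref{eq:hyp} holds at the start of the second part, with
the rescaled restriction of $S(s)f$ as test function, and with $m=m_n+\cO$. By
Proposition~\ref{prop:conv}, at $v=v_{n+1}$ we have
$|\langle\zeta,f_*\rangle|\ge m_n-C\epsilon$.

\paragraph{The new test function.}
The function $R^{-1/2}f_*(x/R)$ is supported in $[0,R]$, and its integral is at most
$R^{1/2}$ in absolute value. Subtract from it a bump of width $R_{n+1}/2$, supported
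in $(0,R_{n+1}/2)$, with the same integral. The bump has $L^2$ norm $O(2^{-n/2})$.
After division by $1+O(2^{-n/2})$ we obtain $f_+\in\mathcal F_{n+1}$, since
$2^ln^C=K^{o(1)}$. On $v=v_{n+1}$ it satisfies
$|\int f_+(x_n)\,d\psi|\ge m_n-C\epsilon$. By Lemma~\ref{lem:resc}, replacing $x_n$ by
$x_{n+1}$ changes this integral by $O(\|f_+'\|_{L^2})=\cO$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bondi}]
We first construct the solution for all sufficiently small gravitational constants
$k'$. Fix a real $G_1\in C_c^\infty(1/2,1)$ with $\|G_1'\|_{L^2}=1$. For a large $n_0$
set
\[
G(v)=\alpha R_{n_0}^{1/2}G_1(v/R_{n_0})\quad\text{on }[0,v_{n_0}],\qquad
\alpha^2=1-3v_{n_0}^{-1/3}.
\]
Then $G'/\alpha\in\mathcal F_{n_0}$. By \eqref{eq:ga} and \eqref{eq:gc},
$\zeta_{n_0}\to-G'$ uniformly on $[0,R_{n_0}]$ as $k'\to0$. Choose first $n_0$ large
and then $k'$ small. Proposition~\ref{prop:step} can then be iterated, and it gives
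an admissible $G$ on $[0,\infty)$ with $m_n^2\ge1-\ve$ for all $n\ge n_0$. By
Proposition~\ref{prop:global} the solution is global, satisfies \eqref{eq:close},
and has $M_i\le1$.

For $f\in\mathcal F_n$ we have $\|f\|_\infty^2\le2K_n^{1/200}/R_n$, so the $L^2$ norm
of $f$ on $(0,R_n/K_n)$ tends to zero. Hence
\[
\int_{R_n/K_n}^{R_n}|\zeta_n|^2dx_n\ge m_n^2-o(1).
\]
On $v=v_n$, \eqref{eq:M} gives $-\pa M/\pa x_n\ge(1-\mu)|\zeta_n+\phi/2|^2$. For
$x_n\le R_n$ we have $\mu=o(1)$, and $\int_0^{R_n}|\phi|^2dx_n=o(1)$. So the shell
$R_n/K_n\le x_n\le R_n$ contains mass at least $1-\ve-o(1)$. On this shell
$u\sim x_n=v_n^{1/2+o(1)}$, which tends to infinity. Therefore
$M(u,\infty)\ge1-\ve$ for every $u$, and $M_f\ge1-\ve\ge(1-\ve)M_i$.

By \eqref{eq:Gbound} and $K_n=v_n^{o(1)}$ we have
$|\pa_v^jG|\le Cv^{1/4+\ve-j}$ for $j\le N$, with $C$ independent of $k'$. Apply
\eqref{eq:S1} with $\Lambda=(k/k')^{1/2}$. This gives a solution with the prescribed
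constant $k$ and the same ratio $M_f/M_i$. Its datum $G(v/\Lambda)$ vanishes for
$v\le1$ and satisfies the same bounds with constant $C\Lambda^{-1/4-\ve}$, which is
less than $\ve$ if $k'$ is small.
\end{proof}

\end{document}
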